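\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}
\title{Ultrametric states of the finite dimensional Edwards--Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
I consider the Edwards--Anderson model with Gaussian nearest neighbour couplings at zero field, in any fixed dimension and at any positive temperature. The infinite volume state is selected by a random perturbation whose strength goes to zero. I prove that the overlap in a large window coincides with the overlap of the whole system, and that its distribution converges. It follows that the unperturbed model has a metastate that satisfies all the Ghirlanda--Guerra identities, ultrametricity and a monotone form of overlap equivalence, and in which the TNT scenario is impossible. I also prove, with no perturbation, that Guerra's relation holds as an inequality in every finite volume, and that equality for all moments implies ultrametricity. Whether the overlap distribution is non-trivial is not decided here.
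\end{abstract}

\section{Introduction}

In his review \cite{P} Parisi bases the replica theory of finite dimensional spin glasses on four principles: a non-trivial $P(q)$, stochastic stability, overlap equivalence and ultrametricity. He stresses the prediction that a large window has the same overlap distribution as the whole sample \cite{WIN}. This prediction separates the theory from the TNT scenario \cite{TNT}, where the spin overlap fluctuates but the link overlap does not. The evidence in \cite{P} is mostly numerical.

Here I will prove the prediction on windows for the state selected by an infinitesimal random perturbation. I will deduce that the Gibbs states obtained in this way are stochastically stable and ultrametric, and that their overlaps are equivalent (Theorem \ref{T1}). Then I will remove the perturbation altogether, and show that ultrametricity follows from the best known of the stochastic stability relations (Theorem \ref{T2}). Open questions are listed at the end.

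\section{A brief history}

\subsection{What has been proved}

Write $E$ for the average over both disorder and replicas, and $f_{ab}$ for a function of the overlaps of replicas $a$ and $b$. For a function $\Phi$ of the overlaps of the first $n\ge2$ replicas, put
\begin{equation}
\mathcal G_n(f,\Phi)=nE[\Phi f_{1,n+1}]-E[\Phi]E[f_{12}]-\sum_{a=2}^nE[\Phi f_{1a}] .
\end{equation}
The Ghirlanda--Guerra identities \cite{GG} state that $\mathcal G_n=0$.

\begin{itemize}
\item Consider a bounded positive semidefinite random array $(S^{ab})$ whose law is invariant under permutations of the replicas. Suppose that it satisfies the identities for all $n$ and all bounded measurable $f,\Phi$. Panchenko proved that $S^{23}\ge\min(S^{12},S^{13})$ almost surely \cite{PAN}. The law of the off-diagonal array is then the Ruelle cascade determined by the law of $S^{12}$ \cite{BOOK}.

\item Infinitesimal long range perturbations of short range models were advocated in \cite{FMPP}. With generic perturbations, Contucci, Mingione and Starr obtained ultrametricity for the link overlap of the whole sample \cite{CMS}. This gives no information on windows, hence none on the infinite volume Gibbs states, and it is compatible with the TNT scenario.

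\item Infinite volume states are described by metastates \cite{META}. For these, Arguin and Damron proved stochastic stability of the link overlap in the Edwards--Anderson model \cite{AD}. Read proved ultrametricity for short range mixed $p$-spin models, assuming that the overlap takes finitely many values \cite{READ}.

\item As the dimension goes to infinity, local overlaps converge to the cascade of the Sherrington--Kirkpatrick model \cite{ALMP,GOEL}. These results do not reach arbitrarily large windows in a fixed dimension.
\end{itemize}

Theorem \ref{T1} concerns Gibbs states of the nearest neighbour model in a fixed dimension, with no assumption on the values of the overlap.

\subsection{Conditioning on the replicas}

I call a \emph{Gaussian spin glass} a finite system of Ising spins with weight $e^{H(\sigma)}/Z$, where
\[
H(\sigma)=\sum_i\sqrt{v_i}\,g_i\,\sigma_{A_i},\qquad \sigma_A=\prod_{x\in A}\sigma_x ,
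\]
and the $g_i$ are independent standard Gaussian variables. The covariance of $H$ is a function $C(\sigma\tau)$ of the sitewise product of two configurations. Brackets denote Gibbs averages and a semicolon denotes a covariance. Put $F=E\log Z$. Along a family of covariances $C+sK$, integration by parts gives
\begin{equation}\label{IBP}
F'=\tfrac12\big(K(1)-EK_{12}\big),\qquad
F''=-\tfrac12E\big[K_{12}^2-4K_{12}K_{13}+3K_{12}K_{34}\big].
\end{equation}
In particular two free energies differ by at most the maximum difference of the two covariances.

The joint law of disorder and replicas is invariant under the gauge transformations $\sigma^a\to\eta\sigma^a$, $g_i\to\eta_{A_i}g_i$. Hence the conditional mean of a gauge invariant quantity given $\sigma^1$ is a constant. Given $\sigma^1,\sigma^2$, it is a function of $\sigma^1\sigma^2$.

I will use two recent tools. The first is the log-concavity of the disorder given the replicas, which I take from \cite{BM,MMP,ALMP}. The second is the concavity of $F$ in the variances \cite{CHI,ALMP}. I recall their short proofs in the form I need.

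\begin{lemma}\label{BL}
Fix $\sigma^1,\dots,\sigma^k$. If $\Psi(g)$ is linear, then $\Var(\Psi\mid\sigma^1,\dots,\sigma^k)\le|\nabla\Psi|^2$. If $\Psi$ is smooth and $\partial_i\Psi=\sqrt{v_i}\lan\psi;\sigma_{A_i}\ran$ for all $i$, where the bounded function $\psi(\sigma)$ may depend on $g$ and on the fixed replicas, then
\begin{equation}\label{POI}
\Var(\Psi\mid\sigma^1,\dots,\sigma^k)\le\frac1k\,E\big[\lan\psi;\psi\ran\mid\sigma^1,\dots,\sigma^k\big].
\end{equation}
\end{lemma}

\begin{proof}
The conditional density of $g$ is proportional to
\[
\exp\Big(-\tfrac12|g|^2+\sum_{a\le k}H(\sigma^a)-k\log Z\Big).
\]
The Hessian of minus its logarithm is $1+kM$, where $M$ is the Gibbs covariance matrix of the variables $\sqrt{v_i}\sigma_{A_i}$. By the Brascamp--Lieb inequality \cite{BRL}, the conditional variance is at most the conditional mean of $\nabla\Psi\cdot(1+kM)^{-1}\nabla\Psi$. This gives the first bound. For the second, put $Y_y=\sum_iy_i\sqrt{v_i}\sigma_{A_i}$. Then
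\[
\nabla\Psi\cdot(1+kM)^{-1}\nabla\Psi=\sup_y\big(2\lan\psi;Y_y\ran-k\lan Y_y;Y_y\ran-|y|^2\big)\le\lan\psi;\psi\ran/k .\qedhere
\]
\end{proof}

For a function $f$ of $\sigma^1\sigma^2$ with $Ef_{12}=0$, I write $\bar f(\sigma)=\lan f(\sigma\,\cdot)\ran$ and
\begin{equation}\label{MOMS}
a_2=Ef_{12}^2,\qquad a_3=Ef_{12}f_{13},\qquad a_4=Ef_{12}f_{34}.
\end{equation}

\begin{lemma}\label{CONC}
$F$ is concave in the variances.
\end{lemma}

\begin{proof}
Apply (\ref{POI}) with $k=2$ to $\Psi=\bar f(\sigma^1)-\bar f(\sigma^2)$. Its conditional mean is an antisymmetric function of the two replicas that depends only on $\sigma^1\sigma^2$, so it vanishes. We get $2a_3-2a_4\le a_2-2a_3+a_4$. For $f=K-EK_{12}$ this says that $F''\le0$.
\end{proof}

\section{The stochastically stable state}

\subsection{General considerations}

Fix $D\ge1$ and $\beta>0$. Let $\Lambda_L=\{0,\dots,L-1\}^D$, with periodic boundary conditions, and $N=L^D$. For $u=\sigma\tau$ and a finite non-empty $A\subset\mathbb Z^D$, the overlap of type $A$ is
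\[
N^{-1}\sum_{x\in\Lambda_L}\prod_{y\in A}u_{x+y}.
\]
I list the overlaps in a vector $\mathbf Q_L=(Q_0,Q_1,\dots)$. Here $Q_0=q$ is the spin overlap, $Q_1$ is the link overlap averaged over the $D$ directions, and $Q_2,Q_3,\dots$ run over all types $A$. Let $n_j$ be the number of spins in the product that defines $Q_j$. Choose $c_j>0$ with $\sum_jc_jn_j<\infty$, and put
\begin{equation}
R_j=\begin{cases}Q_j^2&n_j\text{ odd},\\ (1+Q_j)^2/4&n_j\text{ even},\end{cases}
\qquad R=\sum_jc_jR_j,\qquad \xi(\mathbf Q)=e^{R}.
\end{equation}
Thus $R_0=q^2$, while $R_1$ is a strictly increasing function of the link overlap.

The model is
\begin{equation}\label{MODEL}
H(\sigma)=\beta\sum_eJ_e\sigma_e+\sqrt{\epsilon N}\,X_L(\sigma),\qquad EX_L(\sigma)X_L(\tau)=\xi(\mathbf Q_L(\sigma\tau)).
\end{equation}
The sum runs over the bonds $e=\{x,y\}$, the $J_e$ are independent standard Gaussian variables, and $X_L$ is an independent centred Gaussian field. Since $\xi$ is a non-negative combination of even products of the $u_x$, this is a Gaussian spin glass with spin flip symmetry. I write $E_{L,\epsilon}$ for its average and $F_L(\epsilon)$ for its free energy. At $\epsilon=0$ it is the Edwards--Anderson model.

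Take any sequence $\epsilon_L\to0$, and extend everything periodically to $\mathbb Z^D$. The joint law of the couplings, the Gibbs measure, the replicas and their overlaps has weak limits along subsequences. I call such a limit a \emph{limit state}. I denote its variables by $(J,\Gamma,(\sigma^a),(\mathbf Q^{ab}))$ and its average by $\EE$. Given $J$ and $\Gamma$, the replicas are independent samples from $\Gamma$.

A limit state carries two kinds of overlaps. The \emph{global} overlaps $\mathbf Q^{ab}$ are inherited from the whole torus. The \emph{window} overlaps are
\[
\mathbf W^{ab}=\lim_{\ell\to\infty}\mathbf Q_\ell\big(\sigma^a\sigma^b|_{\Lambda_\ell}\big).
\]
This limit exists almost surely by the ergodic theorem, since the terms that wrap around $\Lambda_\ell$ are negligible. When replica indices are omitted, the pair $12$ is meant.

I call the sequence \emph{admissible} if
\begin{equation}
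\epsilon_L\to0,\qquad L\epsilon_L\to\infty .
\end{equation}
The variance of the perturbation is then much larger than the surface and much smaller than the volume.

\begin{theorem}\label{T1}
For all $D\ge1$ and $\beta>0$, every limit state of an admissible sequence has the following properties.
\begin{itemize}
\item[(a)] It is a translation and coupling covariant metastate of the unperturbed model. In every cube it is the Gibbs measure of the unperturbed model, with random boundary weights independent of the couplings touching the cube.

\item[(b)] Window and global overlaps coincide: $\mathbf W^{ab}=\mathbf Q^{ab}$ almost surely.

\item[(c)] The Ghirlanda--Guerra identities hold for all bounded measurable functions $f$ of $\mathbf R=(R_j)_j$. Every $R_j$ is ultrametric; in particular so are $|q|$ and the link overlap. For given $(c_j)$, the law of the array $(\mathbf R^{ab})$ depends neither on the subsequence nor on the admissible sequence.

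\item[(d)] Every $R_j$ is a deterministic non-decreasing function of $R$. The vector $\mathbf R$ is almost surely determined by $|q|$ outside the atoms of the law of $|q|$. It is also determined at the top $q_{\max}$ of the support, if $q_{\max}>0$. If the link overlap is constant, so is $|q|$.

\item[(e)] Let $\EE_0$ be a limit state of the unperturbed periodic model. Then $\EE W_1=\EE_0W_1$ and $\EE\xi(\mathbf W)\ge\EE_0\xi(\mathbf W)$. If $W_1$ is not constant under $\EE_0$, it is not constant under $\EE$, provided that $c_1=1$ and $\sum_{j\ne1}c_j$ is small enough.
\end{itemize}
\end{theorem}

The main new point is (b). It carries the structure of the global overlaps over to the Gibbs states. The proof occupies this section and the next one.

\subsection{The perturbation disappears locally}

If $u$ and $u'$ differ on at most $m$ sites, then $Q_j$ changes by at most $2n_jm/N$. Therefore
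\begin{equation}\label{LIP}
N\big|\xi(\mathbf Q_L(u))-\xi(\mathbf Q_L(u'))\big|\le\kappa m,\qquad \kappa=4e^{\sum_jc_j}\sum_jc_jn_j .
\end{equation}

Fix a cube of side $\ell$. Let $\hat\sigma$ be obtained from $\sigma$ by setting the spins of the cube to $+1$. Let $\hat H$ be (\ref{MODEL}) with $X_L(\sigma)$ replaced by $X_L(\hat\sigma)$. The Gibbs measure of $\hat H$ satisfies the unperturbed DLR equations in the cube.

The sum of the two relative entropies between the Gibbs measures of $H$ and $\hat H$ is $\lan H-\hat H\ran_H-\lan H-\hat H\ran_{\hat H}$. By (\ref{LIP}), the covariances of $H-\hat H$ with $H$ and with $\hat H$ are bounded by $\kappa\epsilon\ell^D$. Integration by parts then bounds the mean of this sum by $4\kappa\epsilon\ell^D$. By Pinsker's inequality the two measures have the same limit. So $\Gamma$ is almost surely a Gibbs state of the unperturbed model.

Translation invariance is inherited from the torus. For a finite set $B$ of bonds define the probability measure
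\begin{equation}\label{CAV}
\Gamma^B\propto\exp\Big(-\beta\sum_{e\in B}J_e\sigma_e\Big)\,\Gamma .
\end{equation}
On the torus, $\Gamma^B$ and the couplings outside $B$ are jointly independent of the couplings $J_B$ in $B$. This passes to the limit, since (\ref{CAV}) is continuous in $(J,\Gamma)$. It is the property of coupling covariance.

Finally, let $B$ be the set of bonds touching a cube. By the DLR equations, the spins of the cube are uniform under $\Gamma^B$ and independent of the others. The marginal of $\Gamma^B$ on the outer boundary is therefore the required boundary weight. This proves (a).

\subsection{Window overlaps}

Averaging over a larger region can only decrease the fluctuations of the overlap. The next lemma gives a bound in the opposite direction: a window fluctuates no more than a slightly perturbed torus of the same size. Concavity is also used to compare a window with the system in \cite{DYSON}, for long range models.

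Define $m_\ell(\delta)$ by
\[
F_\ell(\delta)-F_\ell(0)=\tfrac12\delta\ell^D\big(\xi(\mathbf 1)-m_\ell(\delta)\big).
\]
By Lemma \ref{CONC} the left side is at least $\delta F_\ell'(\delta)$. So (\ref{IBP}) gives
\begin{equation}\label{CHORD}
m_\ell(\delta)\le E_{\ell,\delta}\,\xi(\mathbf Q_\ell).
\end{equation}

\begin{lemma}\label{WINDOW}
For $3\le\ell<L$, $\epsilon\ge0$ and $\delta>0$,
\begin{equation}\label{KEY}
E_{L,\epsilon}\,\xi\big(\mathbf Q_\ell(\sigma^1\sigma^2|_{\Lambda_\ell})\big)\le m_\ell(\delta)+\frac{12D\beta^2}{\ell\delta}+\frac{4\kappa\epsilon}{\delta}.
\end{equation}
\end{lemma}

\begin{proof}
Add to the system of side $L$ an independent term $\sqrt{\delta\ell^D}X_\ell(\sigma|_{\Lambda_\ell})$, and let $I$ be the resulting increase of the free energy. By Lemma \ref{CONC}, $I$ is bounded by its first order value:
\[
I\le\tfrac12\delta\ell^D\Big(\xi(\mathbf 1)-E_{L,\epsilon}\,\xi\big(\mathbf Q_\ell(\sigma^1\sigma^2|_{\Lambda_\ell})\big)\Big).
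\]

To bound $I$ from below, decouple the window. Remove the $2D\ell^{D-1}$ bonds that join it to its complement. Insert the $D\ell^{D-1}$ bonds that make it a torus. Replace $X_L(\sigma)$ by $X_L(\hat\sigma)$. These operations change the covariance, and hence the free energy, by at most $3D\beta^2\ell^{D-1}+\kappa\epsilon\ell^D$. This holds both with and without the added term.

In the decoupled system the partition function factorizes, and the increase is exactly $F_\ell(\delta)-F_\ell(0)$. Thus
\[
I\ge\tfrac12\delta\ell^D\big(\xi(\mathbf 1)-m_\ell(\delta)\big)-6D\beta^2\ell^{D-1}-2\kappa\epsilon\ell^D .
\]
The two bounds give (\ref{KEY}).
\end{proof}

Let $h$ be the supremum of $\EE\xi(\mathbf W)$ over the limit states of \emph{all} sequences tending to zero, admissible or not. Fix an admissible sequence $\epsilon_\ell$ and put $\delta=\epsilon_\ell$ in (\ref{KEY}). First let $L\to\infty$ along the systems that define any limit state. Then let $\ell\to\infty$. Both error terms vanish, and we obtain
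\begin{equation}\label{LOWER}
h\le\liminf_{\ell\to\infty}m_\ell(\epsilon_\ell).
\end{equation}

I now turn to the easy direction. On the torus, translation invariance shows that the conditional mean of $u_{A+x}$ given $\mathbf Q_L$ is the global overlap of type $A$. Test this relation against continuous functions of $\mathbf Q_L$, pass to the limit, and average over $x$. In every limit state we get
\begin{equation}\label{MART}
\EE[\mathbf W\mid\mathbf Q]=\mathbf Q .
\end{equation}
The function
\begin{equation}\label{STRONG}
\xi-\tfrac14\sum_jc_jQ_j^2=(e^R-R)+\Big(R-\tfrac14\sum_jc_jQ_j^2\Big)
\end{equation}
is convex in $\mathbf Q$. Indeed $R$ is convex and non-negative, $e^r-r$ is convex and increasing for $r\ge0$, and the last bracket is a sum of convex functions of one variable. Jensen's inequality and (\ref{MART}) give
\begin{equation}\label{JENSEN}
\EE\xi(\mathbf W)-\EE\xi(\mathbf Q)\ge\tfrac14\sum_jc_j\,\EE(W_j-Q_j)^2 .
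\end{equation}

In particular $\limsup_LE_{L,\epsilon_L}\xi(\mathbf Q_L)\le h$. Together with (\ref{CHORD}) and (\ref{LOWER}), this shows that for every admissible sequence
\begin{equation}\label{LIMIT}
\lim_Lm_L(\epsilon_L)=\lim_LE_{L,\epsilon_L}\xi(\mathbf Q_L)=h .
\end{equation}
Its limit states therefore satisfy $\EE\xi(\mathbf Q)=h\ge\EE\xi(\mathbf W)$. By (\ref{JENSEN}), $\mathbf W=\mathbf Q$. This proves (b).

The clustering property of \cite{P} follows in averaged form. With $G(x|q)=\EE[u_0u_x\mid q]$,
\[
\lim_{\ell\to\infty}\ell^{-D}\sum_{x\in\Lambda_\ell}G(x|q)=\EE[u_0W_0\mid q]=q\,\EE[u_0\mid q]=q^2 .
\]

\subsection{The probability distribution of the overlap}\label{LAW}

I will use the following remark twice. Suppose that smooth functions $\phi_L(t)$ are concave in $t$ and convex in $\sqrt t$, and converge to $\phi$ near $t=1$. The two properties order the one-sided derivatives of $\phi$ in opposite ways. Hence $\phi$ is differentiable at $1$, and $\phi_L'(1)\to\phi'(1)$. A free energy has both properties when $t$ multiplies the covariance of an independent part of the Hamiltonian.

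Let $K=\prod_jR_j^{k_j}$ be a monomial, and let $b=\prod_jc_j^{k_j}/k_j!$ be its coefficient in $\xi$. Put $\xi_t=\xi+(t-1)bK$. For $t$ near $1$ this is again the covariance of a Gaussian spin glass. It satisfies (\ref{LIP}) with $2\kappa$ in place of $\kappa$. It is convex by (\ref{STRONG}), because $K$ is a polynomial in finitely many $Q_j$.

These are the only properties of the continuous function $\xi$ used to prove (\ref{LIMIT}). Therefore
\[
\phi_L(t)=\frac{F_L(\epsilon_L;\xi_t)-F_L(0)}{\epsilon_LN}
\]
converges, to a limit that does not depend on the admissible sequence. By the remark, so does $\phi_L'(1)=\frac b2(1-E_{L,\epsilon_L}K_{12})$. All the joint moments of $\mathbf R$ converge, so the law of $\mathbf R$ has a unique limit $\rho$. In particular $P(q)$ converges.

Next replace $\beta$ by $\sqrt t\beta$. The free energy per site has a thermodynamic limit, which by (\ref{IBP}) is the same for all sequences $\epsilon_L\to0$. Its derivative in finite volume at $t=1$ is $\frac12D\beta^2(1-EQ_1)$. The remark and (\ref{MART}) give $\EE W_1=\EE_0W_1$. The inequality in (e) holds because $\EE\xi(\mathbf W)=h$.

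For the last claim in (e), take $c_1=1$, $\theta=\sum_{j\ne1}c_j$ and $\chi(x)=\exp((1+x)^2/4)$. Then
\[
\EE\chi(W_1)\ge e^{-\theta}\,\EE\xi(\mathbf W)\ge e^{-\theta}\,\EE_0\chi(W_1).
\]
If $W_1$ is not constant under $\EE_0$, strict convexity makes the right side larger than $\chi(\EE_0W_1)=\chi(\EE W_1)$ for small $\theta$. So $W_1$ is not constant under $\EE$. This proves (e).

\subsection{Stochastic stability}

Keep $K$ and $b$ as above. The Hamiltonian contains an independent term $\sqrt s\,Y(\sigma)$, where $Y$ has covariance $K$ and $s=b\epsilon_LN\to\infty$. I follow the argument used for the random field in \cite{ALMP}.

By gauge invariance $E[Y(\sigma^1)\mid\sigma^1]$ is constant. Since $K(1)=1$, Lemma \ref{BL} gives $\Var Y(\sigma^1)\le1$. Integration by parts gives
\[
E[\Phi\,Y(\sigma^1)]=\sqrt s\;E\Big[\Phi\Big(1+\sum_{a=2}^nK_{1a}-nK_{1,n+1}\Big)\Big].
\]
Subtracting $E[\Phi]\,E[Y(\sigma^1)]$, we find $|\mathcal G_n(K,\Phi)|\le\|\Phi\|_\infty/\sqrt s$.

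In the limit the identities hold for all monomials $K$ and all continuous $\Phi$. They are equalities between measures on a compact space, so they extend to bounded measurable functions. For $n=2$ they imply
\begin{equation}\label{HALF}
\operatorname{Law}(\mathbf R^{12},\mathbf R^{13})\ge\tfrac12\,\rho\otimes\rho .
\end{equation}

\section{Ultrametricity and overlap equivalence}

\subsection{All the overlaps live on one tree}

The arrays $R_j$, $R_j+R_k$ and $R$ are positive semidefinite and satisfy the identities. By Panchenko's theorem they are all ultrametric. By (b), this is a statement about the Gibbs state $\Gamma$.

I now repeat his synchronization argument \cite{SYNC}. Suppose that $R_j^{12}<R_j^{13}$ and $R_k^{12}>R_k^{13}$. Ultrametricity gives $R_j^{23}=R_j^{12}$ and $R_k^{23}=R_k^{13}$. Then $R_j+R_k$ is strictly smaller on the pair $23$ than on both other pairs, an event of probability zero.

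By (\ref{HALF}), the support of $\rho$ is therefore totally ordered in the coordinatewise order. Since all the $c_j$ are positive, each $R_j$ is a non-decreasing function of $R$. The law $\rho$ determines these functions, and it determines the law of the array $(R^{ab})$. With Section \ref{LAW} this completes the proof of (c).

Consider the values of $|q|$ that correspond to more than one point of the support. They span intervals of values of $R$ with disjoint interiors, so they are countably many. Those that are not atoms have total probability zero. This proves the first two claims of (d).

\subsection{The delta peak and the TNT scenario}

The replica theory predicts an atom at the top of $P(q)$, where the previous argument says nothing. Here I use the fact that the overlaps belong to a metastate on a connected lattice.

\begin{lemma}\label{TOP}
Let $S$ be the spin overlap or the link overlap, and let $S_*$ be the top of its support. In the first case assume $S_*>0$. Almost surely, $S^{12}=S^{13}=S_*$ implies $\mathbf R^{12}=\mathbf R^{13}$.
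\end{lemma}

\begin{proof}
By the Dovbysh--Sudakov representation \cite{BOOK}, $S^{ab}=w_a\cdot w_b$ for $a\ne b$, where the $w_a$ are conditionally i.i.d.\ vectors of a separable Hilbert space. Each $w_a$ is a limit of other terms of the sequence, so $|w_a|^2\le S_*$. Hence $S^{12}=S^{13}=S_*$ forces $w_1=w_2=w_3$ and $S^{23}=S_*$.

By (b), the overlaps are translation invariant functions of the configurations. Fix $\Gamma$ and $\tau=\sigma^1$. Whenever the conditioning event has positive mass, put
\[
\mu=\Gamma\big(\,\cdot\mid S(\tau,\cdot)=S_*\big),\qquad \Phi=R_j(\tau,\cdot).
\]
We must show that $\Phi$ is $\mu$-almost surely constant.

Let $s_i$ be the site spins in the first case and the bond variables $\sigma_e$ in the second. Let $M$ be their covariance matrix under $\mu$, in a window containing $n$ of them, and let $S_n$ be the overlap in this window. Two samples from $\mu$ have overlap $S_*$, so
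\[
n^{-2}\operatorname{tr}M^2=\mu^{\otimes4}\big((S_n^{12})^2-2S_n^{12}S_n^{13}+S_n^{12}S_n^{34}\big)\to0 .
\]
Since $|\Phi|\le1$, we have $\sum_i\mu(\Phi;s_i)^2\le\|M\|=o(n)$. Averaging over $(\Gamma,\tau)$ and using translation invariance, we obtain $\mu(\Phi;s_i)=0$ almost surely for every $i$.

This identity survives local changes of the couplings. By (\ref{CAV}), the law of $(J_B,\Gamma^B,\tau)$ is equivalent to a product measure, in which $J_B$ has Lebesgue measure and $\tau$ is sampled from $\Gamma^B$. Neither $\Phi$ nor the conditioning event depends on $J_B$. So the identity holds for almost all $J_B$, and by continuity for all $J_B$. Thus, almost surely,
\begin{equation}\label{TILT}
\mu_t(\Phi;s_i)=0,\qquad \mu_t\propto e^{\sum_et_e\sigma_e}\mu ,
\end{equation}
for all $i$ and all finitely supported $t$.

In the case of the spin overlap, take $e=\{x,y\}$ and differentiate $\mu_t(\Phi;\sigma_x)=0$ in $t_e$. Using $\sigma_x\sigma_e=\sigma_y$ and (\ref{TILT}), we get
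\[
\mu_t(\sigma_x)\,\mu_t(\Phi;\sigma_e)=0 .
\]
The spatial average of $\mu(\sigma_z)^2$ is $S_*>0$, so $\mu(\sigma_z)\ne0$ for some $z$. The mixed derivative of $\mu(\sigma_xe^{\sum t_e\sigma_e})$ along a simple path from $x$ to $z$ equals $\mu(\sigma_z)$ at $t=0$. Hence the first factor is not identically zero, when $t$ ranges over any finite set of bonds containing this path. By analyticity the second factor vanishes identically.

In both cases, therefore, $\mu_t(\Phi;\sigma_e)=0$ for all $e$ and $t$. So $\mu_t(\Phi)$ does not depend on $t$, and $\Phi-\mu(\Phi)$ is orthogonal to every product of bond variables. But $\Phi$ is even under the global spin flip, so it is a measurable function of these variables. It is therefore constant.
\end{proof}

By spin flip symmetry, the lemma also holds with $|q|$ in place of $q$. By (\ref{HALF}), if $\rho$ charges $\{|q|=q_{\max}\}$ and $q_{\max}>0$, its restriction to this set is concentrated at one point. The same is true at the top value of the link overlap. In particular a constant link overlap forces a constant $|q|$, which excludes the TNT scenario. This completes the proof of Theorem \ref{T1}.

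\section{Guerra's relation without any perturbation}

The relation of Guerra \cite{GG} that is displayed in \cite{P} reads, at zero field and in the variable $|q|$,
\begin{equation}\label{GUERRA}
P(q_{12},q_{34})=\tfrac23P(q_{12})P(q_{34})+\tfrac13P(q_{12})\,\delta(q_{12}-q_{34}).
\end{equation}
It involves only four replicas, while Panchenko's theorem needs identities for any number of them. Its violation is measured by
\[
\Delta(f)=Ef_{12}^2+2(Ef_{12})^2-3Ef_{12}f_{34}.
\]

\begin{theorem}\label{T2}
In every Gaussian spin glass, $\Delta(f)\ge0$ for every function $f$ of $\sigma^1\sigma^2$. Moreover, if $\Phi$ is a function of the products $\sigma^a\sigma^b$ with $a,b\le n$, and $|\Phi|\le1$, then
\begin{equation}\label{RIGID}
|\mathcal G_n(f,\Phi)|\le2(n-1)\big(\Delta(f)\Var f_{12}\big)^{1/4}.
\end{equation}
\end{theorem}

\begin{proof}
We may assume $Ef_{12}=0$. On such functions define a scalar product and two symmetric operators by
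\[
(f,f')=Ef_{12}f'_{12},\qquad(f,Tf')=Ef_{12}f'_{13},\qquad(f,Uf')=Ef_{12}f'_{34}.
\]
Jensen's inequality gives $0\le U\le T$. By gauge invariance,
\[
E[\bar f(\sigma^1)\mid\sigma^1,\sigma^2]=E[\bar f(\sigma^2)\mid\sigma^1,\sigma^2]=(Tf)(\sigma^1\sigma^2).
\]

Apply (\ref{POI}) with $k=1$ to $\Psi=\bar f(\sigma^1)$. In the notation (\ref{MOMS}) we get $a_3\le a_2-a_3$, that is $T\le\frac12$.

Now take $k=2$ and $\Psi=\bar f(\sigma^1)+\bar f(\sigma^2)$. We have $E\Psi^2=2a_3+2a_4$ and $E\lan\psi;\psi\ran=2a_2-2a_4$, and the conditional mean of $\Psi$ is $2Tf$. So $2a_3+2a_4-4(f,T^2f)\le a_2-a_4$, that is
\begin{equation}\label{OPER}
1-3U\ge2T(1-2T)\ge0 .
\end{equation}
Since $\Delta(f)=(f,(1-3U)f)$, the first claim follows.

Put $f'=(1-2T)f$ and $\Delta=\Delta(f)$. By (\ref{OPER}),
\[
(f',Uf')\le(f',Tf')\le(f,T(1-2T)f)\le\Delta/2 .
\]
The Cauchy--Schwarz inequality for the forms $1-3U$ and $U$ then gives
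\begin{equation}\label{GAP}
a_2-2a_3=(f,(1-3U)f')+3(f,Uf')\le\big(1+\sqrt{3/2}\big)\sqrt{a_2\Delta}.
\end{equation}

Finally, let $\Psi$ be the Gibbs average of $\Phi$ over the replicas $2,\dots,n$. The corresponding $\psi(\sigma)$ is the sum over $a=2,\dots,n$ of the same average with $\sigma^a$ fixed to $\sigma$. By (\ref{POI}) with $k=1$ and gauge invariance, the quadratic form
\[
\mathcal D(\Phi,\Phi)=E\lan\psi;\psi\ran-\Var\Psi
\]
is non-negative. It is at most $(n-1)^2$ when $|\Phi|\le1$, and $\mathcal D(f_{12},f_{12})=a_2-2a_3$. The mixed term is
\[
\mathcal D(\Phi,f_{12})=\sum_{a=2}^nE\big[\Phi\,(f_{1a}-f_{1,n+1})\big]-E[\Phi f_{1,n+1}]=-\mathcal G_n(f,\Phi).
\]
The Cauchy--Schwarz inequality for $\mathcal D$ and (\ref{GAP}) give (\ref{RIGID}).
\end{proof}

There are two consequences for the Edwards--Anderson model at $\epsilon=0$.

\begin{itemize}
\item The finite volume correction to the moment relation discussed in \cite{P} has a sign. For every size and temperature,
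\[
\overline{\lan q_{12}^2q_{34}^2\ran}\le\tfrac23\,\overline{\lan q^2\ran}^{\,2}+\tfrac13\,\overline{\lan q^4\ran},
\]
where the overline is the disorder average. Equivalently, the sample to sample variance of $\lan q^2\ran$ is at most one third of the total variance of $q^2$. The constant is optimal, since this ratio tends to $1/3$ at zero temperature \cite{RS}.

\item Suppose that (\ref{GUERRA}) holds in the limit. Then $\Delta(q^{2p})\to0$ for every $p$. By (\ref{RIGID}), the array of the $q_{ab}^2$ satisfies all the Ghirlanda--Guerra identities in the limit, so $|q|$ is ultrametric. In \cite{PRT,P} ultrametricity was expected to follow from stochastic stability together with overlap equivalence. For Gaussian couplings, relation (\ref{GUERRA}) alone is enough.
\end{itemize}

\section{Conclusions and open questions}

In every dimension and at every positive temperature, the nearest neighbour Edwards--Anderson model has a metastate whose overlaps form a Ruelle cascade. Windows see the same overlap as the whole sample, and the TNT scenario cannot occur in it. If the window link overlap of the periodic model is non-trivial, the cascade can be chosen non-trivial.

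Three things have not been proved.
\begin{itemize}
\item The cascade may be trivial, as the droplet model predicts. Nothing here decides this point in $D=3$.

\item I have not shown that this metastate is the one obtained with periodic boundary conditions at $\epsilon=0$. In some mean field models a small perturbation does change the Gibbs measure \cite{AK}. At $\epsilon=0$, Theorem \ref{T2} reduces ultrametricity to (\ref{GUERRA}).

\item If the law of $|q|$ has an atom other than a positive $q_{\max}$, the other overlaps might still fluctuate on that atom.
\end{itemize}
It would also be interesting to know whether $\rho$ is independent of the coefficients $c_j$.

\begin{thebibliography}{99}
\bibitem{P} G. Parisi, \emph{Some considerations of finite dimensional spin glasses}, arXiv:0711.0369.
\bibitem{WIN} E. Marinari, G. Parisi, F. Ricci-Tersenghi and J. J. Ruiz-Lorenzo, J. Phys. A \textbf{31} (1998) L481.
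\bibitem{TNT} F. Krzakala and O. C. Martin, Phys. Rev. Lett. \textbf{85} (2000) 3013; M. Palassini and A. P. Young, Phys. Rev. Lett. \textbf{85} (2000) 3017.
\bibitem{GG} F. Guerra, Int. J. Mod. Phys. B \textbf{10} (1996) 1675; S. Ghirlanda and F. Guerra, J. Phys. A \textbf{31} (1998) 9149.
\bibitem{PAN} D. Panchenko, \emph{The Parisi ultrametricity conjecture}, Ann. of Math. \textbf{177} (2013) 383.
\bibitem{BOOK} D. Panchenko, \emph{The Sherrington--Kirkpatrick Model}, Springer (2013).
\bibitem{FMPP} S. Franz, M. M\'ezard, G. Parisi and L. Peliti, J. Stat. Phys. \textbf{97} (1999) 459.
\bibitem{CMS} P. Contucci, E. Mingione and S. Starr, \emph{Factorization properties in $d$-dimensional spin glasses}, arXiv:1212.5281.
\bibitem{META} M. Aizenman and J. Wehr, Commun. Math. Phys. \textbf{130} (1990) 489; C. M. Newman and D. L. Stein, Phys. Rev. E \textbf{55} (1997) 5194.
\bibitem{AD} L.-P. Arguin and M. Damron, \emph{Short-range spin glasses and Random Overlap Structures}, arXiv:1010.2677.
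\bibitem{READ} N. Read, \emph{Structural analysis of Gibbs states and metastates in short-range classical spin glasses}, arXiv:2406.13071.
\bibitem{ALMP} P. M. Aronow, P. Lopatto, E. Marinari and G. Parisi, \emph{The local overlap law for the Edwards--Anderson model in high dimension}, arXiv:2612.47098.
\bibitem{GOEL} Goel, \emph{Parisi's replica symmetry breaking holds for nearest-neighbor Edwards--Anderson (1975) spin glasses in high dimension}, Hexagon 2612.07021 (2026).
\bibitem{BM} J. Boursier and J.-C. Mourrat, \emph{Free energy of non-convex multi-species Ising spin glasses with external fields}, arXiv:2610.18350.
\bibitem{MMP} E. Marinari, J.-C. Mourrat and G. Parisi, \emph{The Edwards--Anderson model in large dimension}, arXiv:2612.39737.
\bibitem{CHI} H.-B. Chen, F.-H. Ho and V. Issa, \emph{Free energy of non-convex vector spin glasses}, arXiv:2610.18744.
\bibitem{BRL} H. J. Brascamp and E. H. Lieb, J. Funct. Anal. \textbf{22} (1976) 366, Theorem 4.1.
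\bibitem{DYSON} \emph{Replica symmetry breaking in long-range spin glasses: the Dyson hierarchical model and the one-dimensional ring, with and without a random field}, arXiv:2612.47081.
\bibitem{SYNC} D. Panchenko, \emph{The free energy in a multi-species Sherrington--Kirkpatrick model}, Ann. Probab. \textbf{43} (2015) 3494.
\bibitem{RS} F. Ritort and M. Sales, \emph{A conjectured scenario for order-parameter fluctuations in spin glasses}, arXiv:cond-mat/0003336.
\bibitem{PRT} G. Parisi and F. Ricci-Tersenghi, J. Phys. A \textbf{33} (2000) 113.
\bibitem{AK} L.-P. Arguin and N. Kistler, \emph{On small perturbations of a spin glass system}, arXiv:0902.0294.
\end{thebibliography}

\end{document}
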